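\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\operatorname{proj}}

\begin{document}

\title[Projections of invariant sets and measures]{The dimension of the projections of invariant sets and measures on self-affine carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the projections of arbitrary ergodic measures on self-affine carpets and sponges. Our main result is that, under arithmetic conditions on the contraction ratios, the projection of such a measure $\mu$ onto any non-principal line has dimension $\min(\dim\mu,1)$. No independence or mixing is assumed. It follows that if $m$ and $n$ are multiplicatively independent, then no closed $(\times m,\times n)$-invariant subset of the torus has an exceptional non-principal projection. This answers a question of Ferguson, Jordan and Shmerkin. The same holds in every dimension, and for dependent bases $m\neq n$ only rational slopes can be exceptional.
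\end{abstract}

\maketitle

\section{Introduction and statement of results}

For $t\in\R^d$ write $\p_t(x)=t\cdot x$, and call $t$ \textbf{non-principal} if none of its coordinates vanishes. By Marstrand's Projection Theorem \cite{Mar}, a Borel set $\Lambda\subset\R^2$ satisfies
\begin{equation}\label{marstrand}
\dim_H(\p_t\Lambda)=\min(\dim_H\Lambda,1)
\end{equation}
for almost every $t$. The theorem does not name a single direction in which this happens. When $\Lambda$ is invariant under a dynamical system, one hopes to find all of them.

Peres and Shmerkin \cite{PS} proved \eqref{marstrand} in every non-principal direction for products of two self-similar sets satisfying an irrationality condition. Hochman and Shmerkin \cite{HS} did so for the product of a $\times m$-invariant and a $\times n$-invariant set or measure, where $\log m/\log n\notin\Q$. Ferguson, Jordan and Shmerkin \cite{FJS} went beyond products. They treated the self-affine carpets of Gatzouras--Lalley \cite{GL} and of Bara\'nski \cite{Bar}, again under an irrationality condition, and also the $(\times m,\times n)$-invariant sets coded by sofic systems. They left open whether the conclusion holds for every closed $(\times m,\times n)$-invariant set.

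Later work on carpets has concerned measures. Ferguson, Fraser and Sahlsten \cite{FFS} proved the analogue of \eqref{marstrand} for $(\times m,\times n)$-invariant Bernoulli measures, and Almarza \cite{Alm} for Gibbs measures on transitive subshifts of finite type. Bernoulli measures for more general planar diagonal systems were handled by B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a and Wu \cite{BKPW} under strong separation, and by Py\"or\"al\"a \cite{Pyo} with no separation. (For strongly irreducible systems, a class which excludes carpets, see \cite{BHR,BKK}.) In all these results the measure is a product, or its digits are independent or nearly so. In this paper we prove a projection theorem for measures which are only assumed to be ergodic. It also applies in higher dimensions, and in some cases where irrationality fails.

We now describe the setting. Logarithms are to base $2$. Let $d\geq2$, let $D$ be a finite set, and for $i\in D$ let
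\[
S_i(x)=(f_{i,1}(x_1),\ldots,f_{i,d}(x_d)),\qquad f_{i,s}(u)=a_{i,s}u+c_{i,s},
\]
where $0<a_{i,s}<1$ and $f_{i,s}[0,1]\subset[0,1]$. We call $\{S_i\}$ a \textbf{sponge system} if the maps are distinct and, whenever $i\neq i'$ and $s$ is the first index with $f_{i,s}\neq f_{i',s}$, the intervals $f_{i,s}(0,1)$ and $f_{i',s}(0,1)$ are disjoint. A Gatzouras--Lalley system is a sponge system if the less contracted coordinate is listed first. A Bara\'nski system is one in either order. For a word $w=i_1\cdots i_n$ we write $f_{i_1,s}\circ\cdots\circ f_{i_n,s}(u)=a_{w,s}u+c_{w,s}$.

Let $\Pi(\omega)=\lim_n S_{\omega_1}\circ\cdots\circ S_{\omega_n}(0)$ be the coding map on $D^\N$. Let $\nu$ be an ergodic shift-invariant probability measure on $D^\N$, and put $\mu=\Pi\nu$. The measure $\mu$ is exact dimensional \cite[Theorem 2.11]{FH}: its local dimension exists and equals a constant $\dim\mu$ almost everywhere. The Lyapunov exponents are
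\[
\chi_s=\sum_{i\in D}\nu[i]\,(-\log a_{i,s}),
\]
where $[w]$ denotes the cylinder of a word $w$.

Let $G$ be the additive group generated by the numbers $\log a_{i,s}$. For a homomorphism $\psi:G\to\R$ put $\chi_s^\psi=\sum_i\nu[i]\,\psi(-\log a_{i,s})$. When $d=2$, we say that $\nu$ is of \textbf{irrational type} if
\[
\chi_1^\psi/\chi_1\neq\chi_2^\psi/\chi_2\quad\text{for some }\psi.
\]
If the ratios $a_{i,s}=a_s$ do not depend on $i$, this says that $\log a_1/\log a_2\notin\Q$. If the groups generated by $\{\log a_{i,1}\}$ and by $\{\log a_{i,2}\}$ meet only in $0$, then every $\nu$ is of irrational type. If $\log a_{i,1}/\log a_{i,2}\notin\Q$ for at least one $i$, then $\nu$ is of irrational type unless the vector $(\nu[i])_i$ lies on a certain quadric.

We say that the ratios are \textbf{Diophantine} if there is $C$ such that, for arbitrarily large $H$, every non-zero number $\sum k_{i,s}\log a_{i,s}$ with integers $|k_{i,s}|\leq H$ has modulus at least $H^{-C}$. This holds when the ratios are algebraic, by Baker's theorem \cite[Theorem 3.1]{Bak}. It also holds when $G$ has rank at most two, by continued fractions, and for almost every choice of ratios. A similar condition is used in \cite{SU}.

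Our main result is the following.

\begin{thm}\label{main}
Let $\{S_i\}$ be a sponge system in $\R^d$, let $\nu$ be ergodic with $\chi_1<\cdots<\chi_d$, and let $t$ be non-principal. Suppose that one of the following holds.
\begin{enumerate}[\upshape(A)]
\item $d=2$, the measure $\nu$ is of irrational type, and the ratios are Diophantine.
\item The ratios $a_{i,s}=a_s$ do not depend on $i$, and $\log a_s/\log a_{s'}\notin\Q$ for all $s\neq s'$.
\item $d=2$, the group $G$ is cyclic, the numbers $a_{i,s},c_{i,s}$ lie in a number field $\K$, and $t_1/t_2\notin\K$.
\end{enumerate}
Then $\p_t\mu$ is exact dimensional, and
\[
\dim(\p_t\mu)=\min(\dim\mu,1).
\]
\end{thm}

For example, (A) applies to every ergodic measure on a Gatzouras--Lalley carpet whose rectangles have heights in $\{1/2,1/3\}$ and widths in $\{1/5,1/7\}$. The main theorem of \cite{FJS} is reduced there, by \cite[Lemma 4.3]{FJS}, to a homogeneous carpet with uniform fibres, and so it follows from (B) with $d=2$ and $\nu$ Bernoulli. Theorem \ref{main} does not contain the theorem of \cite{Pyo}, which for Bernoulli measures allows overlaps and needs no Diophantine condition.

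The key to the proof is a counting estimate for products of Moran sets whose digits may change arbitrarily from one scale to the next. Let $\lambda=\max_{i,s}(-\log a_{i,s})$, and fix $N\in\N$ and $\delta_1,\ldots,\delta_d>0$. A \textbf{Moran product} consists of words $w_{s,j}\in D^N$, non-empty sets $E_{s,j}$ and scales $\tau_{s,j}$, for $1\leq s\leq d$ and $j\geq1$, with the following properties. We abbreviate $a_{w_{s,j},s}$ to $\varrho_{s,j}$.
\begin{itemize}
\item[(M1)] $E_{s,j}\subset\{c_{v,s}:v\in D^N,\ a_{v,s}=\varrho_{s,j}\}$, distinct points of $E_{s,j}$ are at distance at least $\varrho_{s,j}$, and $|E_{s,j}|\leq\varrho_{s,j}^{-\delta_s}$.
\item[(M2)] $0\leq\tau_{s,1}<N\lambda$, $\ \tau_{s,1}-\tau_{s',1}\in G$ for all $s,s'$, and $\tau_{s,j+1}=\tau_{s,j}-\log\varrho_{s,j}$.
\end{itemize}
A \textbf{string of depth $L$} is a choice $e$ of a point $e_{s,j}\in E_{s,j}$ for every pair $(s,j)$ with $\tau_{s,j}<L$. Its position is
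\[
z(e)=\sum_{\tau_{s,j}<L}t_s2^{-\tau_{s,j}}e_{s,j}.
\]
A word is \textbf{$\eta$-balanced} if each letter $i$ occurs in it with frequency within $\eta$ of $\nu[i]$.

\begin{prop}\label{keyprop}
Under the hypotheses of Theorem \ref{main} there are $\eta_0,P>0$, depending only on the system and on $\nu$, such that the following holds. Fix $N$, $\delta_1,\ldots,\delta_d$ and $\e>0$, and put $\delta=\sum_s\delta_s$. If $L\in\N$ is large enough, then for every Moran product and every interval $I$ of length $2^{-L}$, the number of strings of depth $L$ with position in $I$ is at most
\[
2^{(\max(\delta-1,0)+\e)L+PNb}.
\]
Here $b$ is the number of pairs $(s,j)$ such that $\tau_{s,j}<L$ and $w_{s,j}$ is not $\eta_0$-balanced.
\end{prop}

This is a relative of the slicing theorems of Shmerkin \cite{Shm} and Wu \cite{Wu}. The closest earlier results are those of Algom \cite{Alg} for Bedford--McMullen carpets, of Corso and Shmerkin \cite{CS} in higher dimensions, and of Shmerkin and Usuki \cite{SU} for products of non-homogeneous self-similar sets.

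The idea of reaching a general ergodic measure by applying Shmerkin's $L^q$ estimates to its typical words is due to Jordan and Rapaport \cite{JR}, who worked with self-similar sets. On a carpet the typical words do not form a product of the right size, since the choices available in one coordinate depend on those made in the other. However, as the exponents are distinct, the coordinates of a given letter become visible at very different scales. We use this to reconstruct a typical word from its projection, one range of scales at a time. Within each range the remaining possibilities form a Moran product, determined by what has already been reconstructed. This is why we need an estimate that is uniform over all Moran products.

Our first corollary settles the question from \cite{FJS}. We identify the torus with $[0,1)^d$.

\begin{cor}\label{torus}
Let $2\leq m_1<\cdots<m_d$ be integers, and let $A(x)=(m_1x_1,\ldots,m_dx_d)\bmod 1$. Let $\Lambda$ be a non-empty closed $A$-invariant set, and let $\mu$ be an ergodic $A$-invariant probability measure. Then
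\[
\dim_H(\p_t\Lambda)=\min(\dim_H\Lambda,1)\quad\text{and}\quad\dim(\p_t\mu)=\min(\dim\mu,1)
\]
in each of the following cases:
\begin{enumerate}[\upshape(i)]
\item $\log m_s/\log m_{s'}\notin\Q$ for all $s\neq s'$, and $t$ is non-principal;
\item $d=2$, the bases are arbitrary, $t$ is non-principal, and $t_1/t_2\notin\Q$.
\end{enumerate}
\end{cor}

Rational slopes must be excluded in (ii). If $C$ is the set of numbers with digits $0$ and $1$ in base $4$, then $C\times C$ is $(\times4,\times16)$-invariant and has dimension $1$, while $\dim_H(C+C)=\log3/\log4$.

For the carpets themselves we can drop the irrationality condition of \cite{FJS}, at the cost of an explicit countable set of directions.

\begin{cor}\label{carpets}
Let $\Lambda$ be a Gatzouras--Lalley or Bara\'nski carpet whose maps have coefficients in a number field $\K$. Then \eqref{marstrand} holds for every non-principal $t$ with $t_1/t_2\notin\K$.
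\end{cor}

In Section \ref{sec:discrete} we prove a discrete slicing theorem, and in Section \ref{sec:keyprop} we deduce Proposition \ref{keyprop} from it. Theorem \ref{main} and the corollaries are proved in Section \ref{sec:main}. We write $\mathcal L$ for Lebesgue measure and $\DD_n$ for the partition of $\R$ into half-open dyadic intervals of length $2^{-n}$.

\section{A discrete slicing theorem}\label{sec:discrete}

The theorem of this section is a variant of \cite[Theorem 1.11]{Shm} in which the digits are not driven by a uniquely ergodic system. The proof follows Shmerkin's. As in \cite{SU}, the $L^q$ spectrum of one measure is replaced by the worst case over a family. We give full details, since our separation hypothesis is different from the one in \cite{Shm} and is imposed only on part of the family.

Fix $\delta>0$ and $B\geq1$. A \textbf{digit sequence} is a sequence $\Delta=(E_k,z_k,p_k)_{k\geq0}$, where $E_k$ is a non-empty finite set, $z_k:E_k\to[-B,B]$ is a map, $B^{-1}\leq p_k\leq2^{-\delta}$, and
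\[
|E_0|\cdots|E_{n-1}|\leq B2^{\delta n}\quad\text{for all }n.
\]
For $e\in E_0\times\cdots\times E_{n-1}$ put $z(e)=\sum_{k<n}2^{-k}z_k(e_k)$. Let $\mu_{\Delta,n}$ be the sum, over all such $e$, of a point mass of weight $p_0\cdots p_{n-1}$ at $z(e)$. This measure is supported on $[-2B,2B]$ and has mass at most $B$; for $n=0$ it is the unit mass at $0$. We say that $\Delta$ is \textbf{$(n,R)$-separated} if $|z(e)-z(e')|\geq2^{-Rn}$ for all distinct $e,e'\in E_0\times\cdots\times E_{n-1}$. The shift on sequences is denoted by $\sigma$.

\begin{thm}\label{discrete}
Let $\F$ be a non-empty family of digit sequences with $\sigma\F\subset\F$. Suppose that there are $\kappa>0$, an integer $R\geq2$, and infinitely many $n$ with the following property:
\begin{itemize}
\item[$(*)$] if $L$ is large enough, then for every $\Delta\in\F$ with $\mu_{\Delta,L}(\R)\geq2^{-L}$ there are at least $\kappa L$ integers $0\leq k<L$ such that $\sigma^k\Delta$ is $(n,R)$-separated.
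\end{itemize}
Then for every $\e>0$ and all large $L$,
\[
\mu_{\Delta,L}(I)\leq2^{-(\min(\delta,1)-\e)L}
\]
for all $\Delta\in\F$ and all intervals $I$ of length $2^{-L}$.
\end{thm}

For $q\geq1$ and a finite measure $\alpha$, write $Z_q(\alpha,n)=\sum_{I\in\DD_n}\alpha(I)^q$. In this section $C$ denotes a constant which depends only on $B$ and on the exponents $q$ in use. By Jensen's inequality,
\begin{equation}\label{young}
Z_q(\alpha*\alpha',n)\leq C\alpha(\R)^qZ_q(\alpha',n).
\end{equation}
The measure $\mu_{\Delta,n+m}$ is the convolution of $\mu_{\Delta,n}$ with a copy of $\mu_{\sigma^n\Delta,m}$ scaled by $2^{-n}$. For $I\in\DD_n$ of positive measure, let $\rho_I$ be the normalized restriction of $\mu_{\Delta,n}$ to $I$, rescaled to $[0,1)$. Each interval of $\DD_{n+m}$ receives mass from a bounded number of the intervals $I$, so
\begin{equation}\label{split}
Z_q(\mu_{\Delta,n+m},n+m)\leq C\sum_{I\in\DD_n}\mu_{\Delta,n}(I)^q\,Z_q(\rho_I*\mu_{\sigma^n\Delta,m},m).
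\end{equation}
Together with \eqref{young}, this gives
\begin{equation}\label{submult}
Z_q(\mu_{\Delta,n+m},n+m)\leq C\,Z_q(\mu_{\Delta,n},n)\,Z_q(\mu_{\sigma^n\Delta,m},m).
\end{equation}
Put $W_q(n)=\sup_{\Delta\in\F}Z_q(\mu_{\Delta,n},n)$, so that $B^{-qn}\leq W_q(n)\leq B^q$. By \eqref{submult} and Fekete's lemma, the limit $T(q)=\lim_n-\frac1n\log W_q(n)$ exists, and
\begin{equation}\label{fekete}
W_q(n)\geq C^{-1}2^{-T(q)n}\quad\text{for all }n.
\end{equation}
The function $T$ is finite and non-negative. It is concave on $[1,\infty)$, because $\log Z_q$ is convex in $q$.

We use the following part of Shmerkin's inverse theorem \cite[Theorem 2.1]{Shm}; see \cite[\S2.2]{RS} for this formulation on the line. For a finitely supported measure, $\|\alpha\|_q^q=\sum_x\alpha(x)^q$.

\begin{thm}[Shmerkin]\label{inverse}
Given $q>1$, $\e>0$ and $M_0$, there are an integer $M\geq M_0$ and $\e'>0$ such that the following holds for all large $\ell$. Let $m=\ell M$, and let $\alpha,\rho$ be probability measures on $2^{-m}\Z\cap[0,1)$ with $\|\alpha*\rho\|_q\geq2^{-\e'm}\|\alpha\|_q$. Then there are $A\subset\operatorname{supp}\alpha$, $y\in2^{-m}\Z$ and numbers $r_0,\ldots,r_{\ell-1}$ such that:
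\begin{enumerate}[\upshape(i)]
\item $\|\alpha|_A\|_q\geq2^{-\e m}\|\alpha\|_q$, and $\alpha(x)\leq2\alpha(x')$ for all $x,x'\in A$;
\item $A+y\subset[0,1)$, and for $0\leq k<\ell$ each interval of $\DD_{kM}$ which meets $A+y$ contains exactly $2^{r_kM}$ intervals of $\DD_{(k+1)M}$ which meet $A+y$;
\item the number of $k$ with $r_k\geq1-\e$ is at least $\displaystyle\Big(\frac{-\log\|\rho\|_q^q}{(q-1)m}-\e\Big)\ell$.
\end{enumerate}
\end{thm}

\begin{lemma}\label{flatten}
Suppose that $T$ is differentiable at $q>1$ and that $T(q)<q-1$. For every $\beta>0$ there is $\e_0>0$ such that the following holds for all large $m$. If $\Delta\in\F$, and $\rho$ is a probability measure on $[0,1)$ with $Z_q(\rho,m)\leq2^{-\beta m}$, then
\[
Z_q(\rho*\mu_{\Delta,m},m)\leq2^{-(T(q)+\e_0)m}.
\]
\end{lemma}

\begin{proof}
Write $T=T(q)$ and $u=qT'(q)-T$. Concavity and $T(1)\geq0$ give $T'(q)\leq T/(q-1)$, and hence $u\leq T/(q-1)<1$. Put $b=(1-u)\beta/(4(q-1))$. For $1<q_-<q<q_+$ let
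\[
u_\pm=q\,\frac{T(q_\pm)-T}{q_\pm-q}-T,
\]
so that $u_+\leq u\leq u_-$. Fix $q_\pm$ so close to $q$ that $u_--u_+\leq b$.

Let $\e>0$ be small. The constants implied by $O(\e)$ below depend only on $q$ and $q_\pm$. Choose $M_0$ so large that $C\leq2^{\e M_0}$ for the constants $C$ that occur below, and that
\begin{equation}\label{uniform}
W_p(n)\leq2^{-(T(p)-\e)n}\quad\text{for }n\geq M_0\text{ and }p\in\{q_-,q,q_+\}.
\end{equation}
Let $M$ and $\e'$ be given by Theorem \ref{inverse}, and put $\e_0=\min(\e,\e')/3$.

Let $m'$ be the largest multiple of $M$ not exceeding $m$. Then $Z_q(\rho,m')\leq2^{qM}Z_q(\rho,m)$, and $Z_q(\rho*\mu_{\Delta,m},m)\leq CZ_q(\rho*\mu_{\Delta,m'},m')$ by \eqref{young}. So, at the cost of halving $\e_0$ at the end, it is enough to treat $m=\ell M$ under the weaker assumption $Z_q(\rho,m)\leq2^{-\beta m/2}$. Suppose that the conclusion fails for such an $m$, with $\ell$ large.

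Let $\bar\rho$ and $\bar\mu$ be obtained from $\rho$ and $\mu_{\Delta,m}$ by moving the mass of each interval of $\DD_m$ to its left endpoint. Then $Z_q(\rho*\mu_{\Delta,m},m)\leq C\|\bar\rho*\bar\mu\|_q^q$. The support of $\bar\mu$ meets a bounded number of intervals of $\DD_0$, so the restriction $\alpha$ of $\bar\mu$ to one of them satisfies
\[
\|\alpha\|_q^q\geq\|\bar\rho*\alpha\|_q^q\geq C^{-1}2^{-(T+\e_0)m}.
\]
Also $\|\alpha\|_q^q\leq W_q(m)\leq2^{-(T-\e_0)m}$ for large $m$. Therefore Theorem \ref{inverse} applies to $\bar\rho$ and a normalized translate of $\alpha$. Translating back, we obtain a set $A\subset2^{-m}\Z$ on which $\bar\mu$ is constant up to a factor $2$. It has branching numbers $2^{r_kM}$ with respect to the dyadic grids translated by a multiple of $2^{-m}$, and
\begin{equation}\label{heavy}
\sum_{x\in A}\bar\mu(x)^q\geq2^{-(T+O(\e))m}.
\end{equation}

We first show that $A$ often branches slowly. Let $a$ be the maximum of $\bar\mu$ on $A$. By \eqref{uniform}, $|A|(a/2)^p\leq2^{-(T(p)-\e)m}$ for $p=q_-$ and for $p=q$. Comparing the case $p=q_-$ with \eqref{heavy} gives
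\[
a^{q-q_-}\geq2^{-(T-T(q_-)+O(\e))m}.
\]
The case $p=q$ then gives $|A|\leq2^{(u_-+O(\e))m}$, that is, $\sum_kr_k\leq(u_-+O(\e))\ell$. On the other hand, $r_k\geq1-\e$ for at least $(\beta/(2(q-1))-\e)\ell$ values of $k$. Writing $x_+=\max(x,0)$, we obtain
\begin{equation}\label{slow}
\begin{split}
\sum_k(u_+-r_k)_+&=\sum_k(u_+-r_k)+\sum_k(r_k-u_+)_+\\
&\geq(-b-O(\e))\ell+(2b-O(\e))\ell=(b-O(\e))\ell.
\end{split}
\end{equation}

Next we show that slow branching contradicts \eqref{heavy}. Let $\mathcal A_k$ be the set of intervals of length $2^{-kM}$ in the translated grid which meet $A$. For $I\in\mathcal A_k$ let $I^*$ be its closed $4B2^{-kM}$-neighbourhood, and put
\[
F_k=\sum_{I\in\mathcal A_k}\mu_{\Delta,kM}(I^*)^q.
\]
Then $F_0\leq1$, and $F_\ell$ is at least the sum in \eqref{heavy}. Let $\vartheta$ be $\mu_{\sigma^{kM}\Delta,M}$ scaled by $2^{-kM}$. If $J\in\mathcal A_{k+1}$ is contained in $I\in\mathcal A_k$, then $J^*-\operatorname{supp}\vartheta\subset I^*$, so
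\[
\mu_{\Delta,(k+1)M}(J^*)=\int_{I^*}\vartheta(J^*-x)\,d\mu_{\Delta,kM}(x).
\]
By Jensen's inequality,
\[
\sum_{J\subset I}\mu_{\Delta,(k+1)M}(J^*)^q\leq\mu_{\Delta,kM}(I^*)^q\,\sup_x\sum_{J\subset I}\vartheta(J^*-x)^q .
\]
The intervals $J^*$ have bounded overlap, so the last sum is at most $CW_q(M)$. It has $2^{r_kM}$ terms, so by H\"older's inequality it is also at most
\[
2^{(1-q/q_+)r_kM}\big(CW_{q_+}(M)\big)^{q/q_+}.
\]
The definition of $u_+$ gives $(q/q_+)T(q_+)=T+(1-q/q_+)u_+$. Using \eqref{uniform} and the better of the two bounds, we get
\[
F_{k+1}\leq F_k\,2^{-(T+(1-q/q_+)(u_+-r_k)_+-2\e)M}.
\]
By \eqref{slow}, $F_\ell\leq2^{-(T+(1-q/q_+)b-O(\e))m}$. This contradicts \eqref{heavy} if $\e$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discrete}]
We claim that $T(q)\geq(q-1)\min(\delta,1)$ for all $q>1$. An interval $I$ of length $2^{-L}$ satisfies $\mu_{\Delta,L}(I)\leq2W_q(L)^{1/q}$, so the theorem follows from the claim by taking $q$ large.

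By concavity it suffices to prove the claim when $T$ is differentiable at $q$. Suppose that it fails at such a $q$, and write $T=T(q)$. Choose $\beta_0>0$ with $T+2\beta_0<(q-1)\delta$. Let $\e_0$ be given by Lemma \ref{flatten} for $\beta=\beta_0/(R-1)$.

Let $\Delta\in\F$ be $(n,R)$-separated, with $n$ large, and put $m=(R-1)n$. Each interval of $\DD_{Rn}$ contains $z(e)$ for at most one $e\in E_0\times\cdots\times E_{n-1}$. Hence
\begin{equation}\label{fine}
\sum_{I\in\DD_n}\mu_{\Delta,n}(I)^qZ_q(\rho_I,m)=Z_q(\mu_{\Delta,n},Rn)\leq B2^{-(q-1)\delta n}.
\end{equation}
We split the sum in \eqref{split} into two parts. By Lemma \ref{flatten}, the intervals with $Z_q(\rho_I,m)\leq2^{-\beta_0n}$ contribute at most $CW_q(n)2^{-(T+\e_0)m}$. By \eqref{fine}, the sum of $\mu_{\Delta,n}(I)^q$ over the other intervals is at most $B2^{-(T+\beta_0)n}$, so by \eqref{young} they contribute at most $C2^{-(T+\beta_0)n}W_q(m)$.

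Put $\eta=\min(\e_0,\beta_0)/(2R)$, and let $C_*$ be the constant in \eqref{submult}. We have shown that, for all large $n$,
\begin{equation}\label{gain}
C_*Z_q(\mu_{\Delta,Rn},Rn)\leq2^{-(T+\eta)Rn}\quad\text{if $\Delta\in\F$ is $(n,R)$-separated.}
\end{equation}
By the definition of $T$, for all large $n$ we also have
\begin{equation}\label{noloss}
C_*Z_q(\mu_{\Delta,Rn},Rn)\leq2^{-(T-\kappa\eta/2)Rn}\quad\text{for every }\Delta\in\F.
\end{equation}
Fix $n$ satisfying \eqref{gain}, \eqref{noloss} and $(*)$.

Let $L$ be large. By \eqref{fekete} there is $\Delta\in\F$ with
\begin{equation}\label{extremal}
Z_q(\mu_{\Delta,L},L)\geq C^{-1}2^{-TL}.
\end{equation}
The left side is at most $\mu_{\Delta,L}(\R)^q$, and $T<q-1$. So $\mu_{\Delta,L}(\R)\geq2^{-L}$, and $(*)$ applies to $\Delta$. Some residue class modulo $Rn$ contains at least $\kappa L/(Rn)$ of the integers provided by $(*)$. Cut $[0,L)$ at the members of this class. Apart from two end pieces, this produces $L/(Rn)+O(1)$ intervals of length $Rn$, and at least $\kappa L/(Rn)-1$ of them begin with a separated shift. Iterating \eqref{submult}, and using \eqref{gain} on these intervals and \eqref{noloss} on the rest, we find that
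\[
Z_q(\mu_{\Delta,L},L)\leq C'2^{-(T+\kappa\eta/2)L},
\]
with $C'$ independent of $L$. For large $L$ this contradicts \eqref{extremal}.
\end{proof}

\section{Proof of Proposition \ref{keyprop}}\label{sec:keyprop}

We begin by choosing $\eta_0$ and $P$. In cases (B) and (C) they play no role, and we take both to be $1$. In case (A), take $\psi$ as in the definition of irrational type. Subtracting a multiple of the inclusion $G\subset\R$, and changing sign if necessary, we may assume that $\chi_1^\psi>0>\chi_2^\psi$. Then there are $\eta_0>0$ and $0<c_0\leq C_0$ such that, for every $N$, every $w\in D^N$ and $s=1,2$,
\begin{equation}\label{drift}
\begin{gathered}
|\psi(-\log a_{w,s})|\leq C_0N,\\
(-1)^{s-1}\psi(-\log a_{w,s})\geq c_0N\quad\text{if $w$ is $\eta_0$-balanced.}
\end{gathered}
\end{equation}
We set $P=8C_0\lambda/c_0$.

Now fix $N$ and $\delta_1,\ldots,\delta_d$, and let $\lambda_0=\min_{i,s}(-\log a_{i,s})$. For the rest of this section constants may depend on the system, $\nu$, $t$, $N$ and the $\delta_s$. They do not depend on $n$, $L$ or the Moran product.

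To a Moran product we attach a digit sequence $\Delta$. Say that a pair $(s,j)$ has \textbf{level} $k$ if $k\leq\tau_{s,j}<k+1$. Let $E_k$ be the product of the sets $E_{s,j}$ of level $k$, which is a single point if there are none. Let
\[
z_k(e)=\sum_{(s,j)\text{ of level }k}t_s2^{k-\tau_{s,j}}e_{s,j},\qquad p_k=2^{-\delta-PNb_k},
\]
where $b_k$ is the number of pairs of level $k$ whose word is not $\eta_0$-balanced. Each level contains a bounded number of pairs, and (M1) gives $|E_0|\cdots|E_{n-1}|\leq2^{\delta(n+N\lambda)}$. So $\Delta$ is a digit sequence, for a value of $B$ which is the same for all Moran products. Deleting the pairs of level $0$ and subtracting $1$ from all scales gives another Moran product, whose digit sequence is $\sigma\Delta$. Thus the family $\F$ of these sequences satisfies $\sigma\F\subset\F$.

Every string of depth $L$ has weight $2^{-\delta L-PNb}$ in $\mu_{\Delta,L}$. Hence the conclusion of Theorem \ref{discrete} for $\F$ is precisely Proposition \ref{keyprop}, and it remains to verify $(*)$.

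The \textbf{phase} of a Moran product is the vector $(\tau_{s,1})_s$. We write $\varphi(k)$ for the phase of its $k$-th shift, so that
\[
\varphi_s(k)=\min\{\tau_{s,j}:\tau_{s,j}\geq k\}-k.
\]
The next lemma shows that separation can fail only at certain phases, which do not depend on the digit sets. Let $X_n$ be the set of $x\in\R^d$ such that $\max_s|x_s|\geq2^{-n-N\lambda}$ and each $x_s$ has the form $c_{v,s}-c_{v',s}$, for words $v,v'$ of length at most $N+n/\lambda_0$. There is an integer $C_1$ with $|X_n|\leq2^{C_1n}$ for all $n\geq1$. Put
\[
Y(n,R)=\Big\{\varphi\in[0,N\lambda]^d:\Big|\sum_st_s2^{-\varphi_s}x_s\Big|\leq2^{-Rn}\text{ for some }x\in X_n\Big\}.
\]

\begin{lemma}\label{phase}
If $\sigma^k\Delta$ is not $(n,R)$-separated, then $\varphi(k)\in Y(n,R)$.
\end{lemma}

\begin{proof}
We may assume that $k=0$. By (M1), a string $e$ of depth $n$ has position $\sum_st_s2^{-\tau_{s,1}}c_{v_s,s}$, where $v_s$ is a concatenation of words representing $e_{s,1},e_{s,2},\ldots$ and has length at most $N+n/\lambda_0$. Let $e'$ be another string, with words $v'_s$, which differs from $e$ in coordinate $s$. The intervals $c_{v_s,s}+a_{v_s,s}(0,1)$ and $c_{v'_s,s}+a_{v'_s,s}(0,1)$ are disjoint, by (M1) at the first index where the strings differ. They have the same length, which is at least $2^{-n-N\lambda}$. So the vector $(c_{v_s,s}-c_{v'_s,s})_s$ belongs to $X_n$, and the lemma follows.
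\end{proof}

Suppose that $d=2$, $R\geq2$ and $n$ is large. Let $\varphi\in Y(n,R)$, let $x\in X_n$ be a vector which witnesses this, and put $\theta=\varphi_1-\varphi_2$. The two terms $t_s2^{-\varphi_s}x_s$ nearly cancel, so both $|x_1|$ and $|x_2|$ are at least a constant multiple of $2^{-n}$. Therefore
\begin{equation}\label{slope}
\Big|\frac{t_1}{t_2}+2^\theta\frac{x_2}{x_1}\Big|\leq C2^{-(R-1)n}.
\end{equation}
In particular, $\theta$ lies in one of at most $2^{C_1n}$ intervals of length $C2^{-(R-1)n}$, which depend only on $n$ and $R$.

\subsection*{Case (A)}
Let $\theta(k)=\varphi_1(k)-\varphi_2(k)$, which belongs to $G$ by (M2). Then
\begin{equation}\label{increment}
\theta(k+1)-\theta(k)=\sum_{(s,j)\text{ of level }k}(-1)^{s-1}(-\log\varrho_{s,j}).
\end{equation}
We first show that $\theta(k)$ takes many distinct values. Suppose that $\mu_{\Delta,L}(\R)\geq2^{-L}$, with $L$ large. Since $\mu_{\Delta,L}(\R)\leq B2^{-PNb}$, we have $PNb\leq2L$. There are at least $L/(N\lambda)$ pairs of level less than $L$. So, by \eqref{drift} and \eqref{increment},
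\[
\psi(\theta(L))-\psi(\theta(0))\geq c_0N\cdot\frac{L}{N\lambda}-2C_0Nb\geq\frac{c_0L}{2\lambda}.
\]
Call $k$ a \textbf{record} if $\psi(\theta(k))>\psi(\theta(k'))$ for all $0\leq k'<k$. The increments of $\psi(\theta(k))$ are bounded, so there are at least $2\kappa L$ records in $[0,L)$, for a constant $\kappa>0$. Distinct records have distinct values of $\theta$.

Let $C_2$ be the constant in the Diophantine condition, and let $H$ be one of the large numbers for which that condition holds. Let $n$ be the largest integer such that $H'=2^{(C_1+1)n}$ satisfies $N+H'/\lambda_0\leq H$. Then $H\leq2^{(C_1+2)n}$ if $H$ is large, and infinitely many $n$ arise in this way. If $|k-k'|\leq H'$, then by \eqref{increment} the difference $\theta(k)-\theta(k')$ is an integer combination of the $\log a_{i,s}$ with coefficients of modulus at most $H$. So distinct records with $|k-k'|\leq H'$ satisfy
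\[
|\theta(k)-\theta(k')|\geq2^{-C_2(C_1+2)n}.
\]
Fix an integer $R>C_2(C_1+2)+1$. For large $n$, the remark after \eqref{slope} shows that any $H'$ consecutive integers contain at most $2^{C_1n}$ records with $\varphi(k)\in Y(n,R)$. If $L\geq H'$, there are thus at most $2^{1-n}L\leq\kappa L$ such records in $[0,L)$. By Lemma \ref{phase}, the remaining records give separated shifts. This proves $(*)$.

\subsection*{Case (B)}
Let $\mathbb T=\prod_s\R/(N\chi_s\Z)$ and $\mathbf1=(1,\ldots,1)$. Since $-\log\varrho_{s,j}=N\chi_s$ for all $j$, we have $\varphi(k)=\varphi(0)-k\mathbf1$ in $\mathbb T$. Let $\mathbb T_0$ be the closed subgroup generated by $\mathbf1$, and let $V\subset\R^d$ be its tangent space at $0$.

We claim that $V$ is not contained in any hyperplane $\{v_s=v_{s'}\}$ with $s\neq s'$. Otherwise the image of $\mathbb T_0$ in $\R/(N\chi_s\Z)\times\R/(N\chi_{s'}\Z)$ would be a closed subgroup whose tangent space lies in the diagonal. As $\chi_s/\chi_{s'}$ is irrational, the diagonal line is dense in this two-dimensional torus, so the image would be finite. Some positive integer would then be an integer multiple of both $N\chi_s$ and $N\chi_{s'}$, which is impossible. We may therefore fix $v\in V$ with distinct coordinates.

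For $F(u)=\sum_sb_s2^{-v_su}$ and a set $E\subset[0,1]$ of positive measure, the Tur\'an--Nazarov inequality \cite{Naz} states that
\[
\sup_{[0,1]}|F|\leq C\mathcal L(E)^{-(d-1)}\sup_E|F|,
\]
where $C$ depends only on $d$ and $v$. The functions $2^{-v_su}$ are linearly independent, so $\sup_{[0,1]}|F|$ is comparable to $\max_s|b_s|$. Hence, for $y>0$,
\begin{equation}\label{turan}
\mathcal L\{u\in[0,1]:|F(u)|\leq y\}\leq C\big(y/\max_s|b_s|\big)^{1/(d-1)}.
\end{equation}
Let $\bar Y$ be the image of $Y(n,R)$ in $\mathbb T$, and let $\varphi\in\mathbb T$. If $\varphi+uv\in\bar Y$ and $u\in[0,1]$, then $\varphi'+uv\in Y(n,R)$ for some lift $\varphi'$ of $\varphi$ lying in a fixed bounded set. There are boundedly many such lifts. Applying \eqref{turan} with $b_s=t_s2^{-\varphi'_s}x_s$, for each lift and each $x\in X_n$, we get
\[
\mathcal L\{u\in[0,1]:\varphi+uv\in\bar Y\}\leq C2^{C_1n}2^{-(R-1)n/(d-1)}.
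\]
Fix $R>(d-1)C_1+1$. For large $n$ the right side is at most $1/4$.

A probability measure on $\mathbb T$ which is invariant under translation by $\mathbf1$ is invariant under $\mathbb T_0$, and hence under translation by every $uv$. By Fubini's theorem it gives $\bar Y$ measure at most $1/4$. It follows that, for large $L$, every orbit segment of length $L$ has at most $L/2$ points in $\bar Y$. Indeed, otherwise a weak limit of empirical measures would be invariant and would give the compact set $\bar Y$ measure at least $1/2$. By Lemma \ref{phase}, $(*)$ holds with $\kappa=1/2$.

\subsection*{Case (C)}
Here $\varphi_1(k)-\varphi_2(k)$ always lies in the finite set $\Theta=G\cap[-N\lambda,N\lambda]$, and $2^\theta\in\K$ for $\theta\in\Theta$. We claim that, if $R$ is large, then there are infinitely many $n$ for which no $\varphi\in Y(n,R)$ has $\varphi_1-\varphi_2\in\Theta$. By Lemma \ref{phase}, this gives $(*)$ with $\kappa=1$. The argument is the one used for the projections of the one-dimensional Sierpi\'nski gasket in \cite{Hoc}.

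If the claim fails, then by \eqref{slope}, for every large $n$ there is a number $\zeta_n=-2^\theta x_2/x_1\in\K$, with $\theta\in\Theta$ and $x\in X_n$, such that
\[
|t_1/t_2-\zeta_n|\leq C2^{-(R-1)n}.
\]
The difference $\zeta_n-\zeta_{n+1}$ is a fraction whose denominator has modulus at most $1$. Its numerator is an integer polynomial in the finitely many algebraic numbers $a_{i,s}$, $c_{i,s}$ and $2^\theta$, $\theta\in\Theta$. This polynomial has degree $O(n)$, and the moduli of its coefficients sum to $O(n^2)$. By Liouville's inequality (see \cite[Lemma 5.10]{Hoc}), its value is either $0$ or of modulus at least $2^{-C_3n}$, where $C_3$ does not depend on $R$. If $R>C_3+1$, then $\zeta_n$ must be eventually constant. Hence $t_1/t_2\in\K$, contrary to assumption.

This verifies $(*)$ in all three cases and proves Proposition \ref{keyprop}. \qed

\section{Proof of Theorem \ref{main}}\label{sec:main}

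For $0\leq s\leq d$ let $\xi_s(i)=(f_{i,1},\ldots,f_{i,s})$, so that $\xi_0$ is constant and $\xi_d$ is injective. We apply $\xi_s$ to words and sequences letter by letter. The measures $\nu_s=\xi_s\nu$ are ergodic. Writing $h$ for entropy, put
\[
h_s=h(\nu_s)-h(\nu_{s-1})\geq0,\qquad\gamma=\sum_{s=1}^d\frac{h_s}{\chi_s}.
\]
Note that $\sum_sh_s=h(\nu)$. We will deduce the theorem from the following lemma, in which the constants implied by $O(\e)$ depend only on the system and on $\nu$.

\begin{lemma}\label{frostman}
For every small $\e>0$ there are a compact set $\Omega\subset D^\N$ with $\nu(\Omega)\geq1-\e$, and $L\in\N$, such that for all large multiples $r$ of $L$:
\begin{enumerate}[\upshape(i)]
\item every interval $I$ of length $2^{-r}$ satisfies
\[
\nu\{\omega\in\Omega:\p_t\Pi(\omega)\in I\}\leq2^{-(\min(\gamma,1)-O(\e))r};
\]
\item $\Pi(\Omega)$ can be covered by $2^{(\gamma+O(\e))r}$ cubes of side $2^{-r}$.
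\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta_s=h_s/\chi_s+\e$, so that $\delta=\gamma+d\e$. Choose $0<\eta\leq\eta_0$ so small that, for all $N$ and $s$ and all $\eta$-balanced $w\in D^N$,
\begin{equation}\label{eta}
2^{N(h_s+2\eta)}\leq a_{w,s}^{-\delta_s}.
\end{equation}
Call $w\in D^N$ \textbf{typical} if it is $\eta$-balanced and
\[
\big|-\log\nu_s[\xi_s(w)]-Nh(\nu_s)\big|\leq\eta N\quad\text{for }0\leq s\leq d.
\]
By the ergodic theorem and the Shannon--McMillan--Breiman theorem, we can fix $N$ so large that the atypical words have total measure at most $\e^2/4$, and that $2(N+1)^{|D|}\leq2^{\e N}$. Then we fix $L$ so large that Proposition \ref{keyprop} holds for these $N$, $\delta_s$ and $\e$, and that $2+2\sum_s|t_s|\leq2^{\e L}$.

Write $\omega\in D^\N$ as $w_1w_2\cdots$ with $w_j\in D^N$, and put $\tau_{s,j}=-\log a_{w_1\cdots w_{j-1},s}$. Then
\begin{equation}\label{expansion}
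\p_t\Pi(\omega)=\sum_{s,j}t_s2^{-\tau_{s,j}}c_{w_j,s}.
\end{equation}
Let $\Omega$ be the set of $\omega$ such that, for all $j\geq J_0$:
\begin{enumerate}[(a)]
\item at most $\e j$ of the words $w_1,\ldots,w_j$ are atypical;
\item $|\tau_{s,j+1}-jN\chi_s|\leq\e jN$ for all $s$;
\item $\tau_{s,j}\geq\tau_{s-1,j}+L$ for $2\leq s\leq d$;
\item $\nu[w_1\cdots w_j]\leq2^{-jN(h(\nu)-\e)}$.
\end{enumerate}
This set is compact. Conditions (b), (c) and (d) hold for all large $j$ almost surely; for (c) we use $\chi_{s-1}<\chi_s$. By the ergodic theorem for the $N$-th power of the shift, the frequency of atypical words converges almost surely to a function with integral at most $\e^2/4$. This function is less than $\e$ outside a set of measure $\e/4$. So we can fix $J_0$ with $\nu(\Omega)\geq1-\e$.

Let $r$ be a large multiple of $L$, and let $J=\lceil r/(N(\chi_1-\e))\rceil$. Then $JN=O(r)$, and $\tau_{s,J+1}\geq r$ on $\Omega$ for every $s$, by (b). Fix an interval $I$ of length $2^{-r}$. We bound the number of prefixes $w_1\cdots w_J$ of points $\omega\in\Omega$ with $\p_t\Pi(\omega)\in I$, by specifying such a prefix in three steps.

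\smallskip
\emph{Step 1: labels.} Call an index $j\leq J$ \textbf{exposed} if $j\leq J_0$ or $w_j$ is atypical. The label of an exposed index is the word $w_j$. The label of any other index is the number of times each letter occurs in $w_j$. By (a), the number of possible sequences of labels is at most
\[
|D|^{NJ_0}\,2^J\,(N+1)^{|D|J}\,|D|^{\e NJ}\leq2^{O(\e)r}.
\]
Fix one such sequence. It determines the ratios $a_{w_j,s}$ for $j\leq J$, and hence the scales $\tau_{s,j}$ for $j\leq J+1$.

We refer to $\xi_s(w_j)$ as the \textbf{digit} $(s,j)$. If $j$ is exposed, this digit is known. Otherwise, once the digit $(s-1,j)$ is known (which is no condition if $s=1$), the candidates for it are the words $\xi_s(v)$, where $v$ is typical, has the prescribed letter counts, and satisfies $\xi_{s-1}(v)=\xi_{s-1}(w_j)$.

The candidates define disjoint cylinders of $\nu_s$-measure at least $2^{-N(h(\nu_s)+\eta)}$. Their total measure is at most $\nu_{s-1}[\xi_{s-1}(w_j)]\leq2^{-N(h(\nu_{s-1})-\eta)}$. By \eqref{eta}, there are at most $a_{w_j,s}^{-\delta_s}$ of them.

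The number $c_{v,s}$ depends only on $\xi_s(v)$. Consider the first place at which two candidates differ. The two letters there have the same maps in coordinates $1,\ldots,s-1$ and different maps in coordinate $s$. By the sponge condition, the two intervals $c_{v,s}+a_{w_j,s}(0,1)$ are disjoint. Thus the candidates correspond bijectively to a set $E_{s,j}$ of numbers $c_{v,s}$, and this set satisfies (M1). For exposed $j$ we put $E_{s,j}=\{c_{w_j,s}\}$.

\smallskip
\emph{Step 2: digits with $\tau_{s,j}<r$.} All of these have $j\leq J$. Let $0\leq k<r/L$, and suppose that the digits with $\tau_{s,j}<kL$ have been specified. Consider the pairs $(s,j)$ with
\begin{equation}\label{window}
kL\leq\tau_{s,j}<(k+1)L.
\end{equation}
If $j$ is not exposed and $s\geq2$, then $\tau_{s-1,j}<kL$ by (c). So all the sets $E_{s,j}$ in the range \eqref{window} are already determined. Give them the scales $\tau_{s,j}-kL$ and any words with the prescribed letter counts, and continue each coordinate beyond this range with one-point sets. The result is a Moran product, and the digits in the range \eqref{window} form a string $e$ of depth $L$ in it.

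In \eqref{expansion}, the terms with $\tau_{s,j}<kL$ are known, and those in the range \eqref{window} add up to $2^{-kL}z(e)$. The remaining terms add up to at most $2^{-(k+1)L}\sum_s|t_s|$ in modulus. Since the whole sum lies in $I$, the position $z(e)$ lies in a known interval of length $(1+2\sum_s|t_s|)2^{-L}$. By Proposition \ref{keyprop}, the number of possibilities for $e$ is at most
\[
2^{(\max(\delta-1,0)+2\e)L+PNb^{(k)}},
\]
where $b^{(k)}$ is the number of pairs in the range \eqref{window} for which $w_j$ is not $\eta_0$-balanced. Such words are atypical, so $\sum_kb^{(k)}\leq d\e J$ by (a). Recall that $P$ does not depend on $N$ or $\e$. Multiplying over $k$, we find that this step has at most
\[
2^{(\max(\delta-1,0)+O(\e))r}
\]
outcomes.

\smallskip
\emph{Step 3: digits with $\tau_{s,j}\geq r$ and $j\leq J$.} We specify these in order of increasing $s$. The digit $(s,j)$ has at most $a_{w_j,s}^{-\delta_s}=2^{\delta_s(\tau_{s,j+1}-\tau_{s,j})}$ candidates. By (b), the number of outcomes is at most
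\[
\prod_s2^{\delta_s(\tau_{s,J+1}-r)}\leq2^{JNh(\nu)-\delta r+O(\e)r}.
\]

\smallskip
The digits $(d,j)$ determine the words $w_j$. Since $\max(\delta-1,0)-\delta=-\min(\delta,1)$, the three steps leave at most
\[
2^{JNh(\nu)-\min(\gamma,1)r+O(\e)r}
\]
prefixes. By (d), the cylinder of each has measure at most $2^{-JN(h(\nu)-\e)}$. This proves (i).

For (ii), repeat Steps 1 and 2 without the restriction imposed by $I$. By (M1), Step 2 now has at most $\prod_s2^{\delta_s(r+N\lambda)}$ outcomes. The labels and the digits with $\tau_{s,j}<r$ confine each coordinate of $\Pi(\omega)$ to an interval of length $2^{-r}$, which gives the required cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{frostman}(i), the image of $\nu|_\Omega$ under $\p_t\circ\,\Pi$ has lower local dimension at least $\min(\gamma,1)-O(\e)$ at every point. This image is bounded above by $\p_t\mu$. By the differentiation theorem for measures, the two measures have the same lower local dimension almost everywhere with respect to the smaller one. So $\p_t\mu$ satisfies the same bound on a set of measure at least $1-\e$. Letting $\e\to0$, we see that its lower local dimension is at least $\min(\gamma,1)$ almost everywhere.

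Since $\p_t$ is a Lipschitz map into $\R$, the upper local dimension of $\p_t\mu$ is at most $\min(\dim\mu,1)$ almost everywhere. Finally, $\mu(\Pi(\Omega))>0$, so Lemma \ref{frostman}(ii) gives $\dim\mu\leq\gamma$. All these bounds must therefore coincide.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
The maps $S_i(x)=((x_s+i_s)/m_s)_s$, with $0\leq i_s<m_s$, form a sponge system with $\chi_s=\log m_s$. Expanding the coordinates in the bases $m_s$ lifts $\mu$ to an ergodic measure $\nu$ with $\Pi\nu=\mu$. The statement about $\mu$ follows from case (B) of Theorem \ref{main} when the bases are multiplicatively independent, and from case (C) with $\K=\Q$ when $d=2$ and they are not.

By a theorem of Kenyon and Peres \cite[Theorem 1.1]{KP}, a compact $A$-invariant set $\Lambda$ supports an ergodic measure of dimension $\dim_H\Lambda$. Projecting this measure gives $\dim_H(\p_t\Lambda)\geq\min(\dim_H\Lambda,1)$. The reverse inequality holds for every set.
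\end{proof}

\begin{proof}[Proof of Corollary \ref{carpets}]
Let $\e>0$. By \cite[Lemma 4.3]{FJS} and its proof, some iterate of the system has a subsystem whose maps share a linear part $\operatorname{diag}(a_1,a_2)$, and whose attractor $\Lambda'$ satisfies $\dim_H\Lambda'>\dim_H\Lambda-\e$. This subsystem is again of Gatzouras--Lalley or Bara\'nski type, with coefficients in $\K$. By \cite{GL,Bar}, the supremum of the dimensions of its Bernoulli measures is $\dim_H\Lambda'$.

If $a_1\neq a_2$, order the coordinates so that $a_1>a_2$. We apply case (B) of Theorem \ref{main} to these measures if $\log a_1/\log a_2$ is irrational, and case (C) if it is rational. Either way, \eqref{marstrand} holds for $\Lambda'$.

If $a_1=a_2$, then $\p_t\Lambda'$ is a self-similar set with similarity dimension $\dim_H\Lambda'$. The argument for case (C) in Section \ref{sec:keyprop}, with $\theta=0$, provides $R$ such that, for infinitely many $n$, distinct words of length $n$ in this self-similar system have translation parts at least $2^{-Rn}$ apart. By Hochman's theorem \cite[Corollary 1.2]{Hoc}, such a set has dimension equal to the minimum of $1$ and its similarity dimension. So \eqref{marstrand} again holds for $\Lambda'$.

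Since $\Lambda'\subset\Lambda$, the corollary follows on letting $\e\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alg} A. Algom. Slicing theorems and rigidity phenomena for self-affine carpets. \emph{Proc. Lond. Math. Soc. (3)}, 121:312--353, 2020.

\bibitem{Alm} J. I. Almarza. CP-chains and dimension preservation for projections of $(\times m,\times n)$-invariant Gibbs measures. \emph{Adv. Math.}, 304:227--265, 2017.

\bibitem{Bak} A. Baker. \emph{Transcendental Number Theory}. Cambridge University Press, 1975.

\bibitem{Bar} K. Bara\'nski. Hausdorff dimension of the limit sets of some planar geometric constructions. \emph{Adv. Math.}, 210:215--245, 2007.

\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.}, 216:601--659, 2019.

\bibitem{BKK} B. B\'ar\'any, A. K\"aenm\"aki and I. Kolossv\'ary. Projections of self-affine sets onto lines. arXiv:2607.14740, 2026.

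\bibitem{BKPW} B. B\'ar\'any, A. K\"aenm\"aki, A. Py\"or\"al\"a and M. Wu. Scaling limits of self-conformal measures. Preprint, 2023.

\bibitem{CS} E. Corso and P. Shmerkin. Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$. arXiv:2409.04608, 2024.

\bibitem{FH} D.-J. Feng and H. Hu. Dimension theory of iterated function systems. \emph{Comm. Pure Appl. Math.}, 62:1435--1500, 2009.

\bibitem{FFS} A. Ferguson, J. M. Fraser and T. Sahlsten. Scaling scenery of $(\times m,\times n)$ invariant measures. \emph{Adv. Math.}, 268:564--602, 2015.

\bibitem{FJS} A. Ferguson, T. Jordan and P. Shmerkin. The Hausdorff dimension of the projections of self-affine carpets. \emph{Fund. Math.}, 209:193--213, 2010.

\bibitem{Hoc} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math. (2)}, 180:773--822, 2014.

\bibitem{HS} M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math. (2)}, 175:1001--1059, 2012.

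\bibitem{JR} T. Jordan and A. Rapaport. Dimension of ergodic measures projected onto self-similar sets with overlaps. \emph{Proc. Lond. Math. Soc. (3)}, 122:191--206, 2021.

\bibitem{KP} R. Kenyon and Y. Peres. Measures of full dimension on affine-invariant sets. \emph{Ergodic Theory Dynam. Systems}, 16:307--323, 1996.

\bibitem{GL} S. P. Lalley and D. Gatzouras. Hausdorff and box dimensions of certain self-affine fractals. \emph{Indiana Univ. Math. J.}, 41:533--568, 1992.

\bibitem{Mar} J. M. Marstrand. Some fundamental geometrical properties of plane sets of fractional dimensions. \emph{Proc. London Math. Soc. (3)}, 4:257--302, 1954.

\bibitem{Naz} F. L. Nazarov. Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type. \emph{St. Petersburg Math. J.}, 5:663--717, 1994.

\bibitem{PS} Y. Peres and P. Shmerkin. Resonance between Cantor sets. \emph{Ergodic Theory Dynam. Systems}, 29:201--221, 2009.

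\bibitem{Pyo} A. Py\"or\"al\"a. The dimension of projections of planar diagonal self-affine measures. arXiv:2410.03401, 2024.

\bibitem{RS} E. Rossi and P. Shmerkin. On measures that improve $L^q$ dimension under convolution. \emph{Rev. Mat. Iberoam.}, 36:2217--2236, 2020.

\bibitem{Shm} P. Shmerkin. On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions. \emph{Ann. of Math. (2)}, 189:319--391, 2019.

\bibitem{SU} P. Shmerkin and S. Usuki. Markov-driven self-similar measures and non-homogeneous slicing. arXiv:2611.00962, 2026.

\bibitem{Wu} M. Wu. A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets. \emph{Ann. of Math. (2)}, 189:707--751, 2019.

\end{thebibliography}

\end{document}
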